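\documentclass{article}
\usepackage[british]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{question*}{Questions}
\numberwithin{equation}{proposition}

\newcommand{\isoto}{\xrightarrow{\sim}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\AAA}{\mathbf{A}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
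\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\RHom}{R\underline{Hom}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\Dzc}{D^{(b)}_{zc}}

\title{Nearby Cycles over General Bases and Local Acyclicity\\ on Rigid Analytic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a flattening theorem for Zariski-constructible sheaves on rigid analytic varieties in characteristic zero. On a quasi-compact part of a family without boundary, every such sheaf agrees generically with a universally locally acyclic complex, after a finite cover of the base by local alterations. The coefficients may be $p$-torsion, where $p$ is the residue characteristic. This yields nearby cycles over bases of any dimension, with an analogue of Orgogozo's constructibility and base change theorem. For arbitrary maps, we deduce that universal local acyclicity is detected by vanishing cycles along discs, and we prove the Künneth formula and the Thom--Sebastiani theorem. This answers two questions of Tong Zhou. We also construct the relative perverse t-structure.
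\end{abstract}

\tableofcontents

\section{Introduction}\label{sec_intro}

Over a base of dimension greater than one, the local cohomology of a map need not be constructible or compatible with base change. The blow-up of a point in the plane is already an example. Pierre Deligne defined nearby cycles in this generality (see \cite{Lau83}), and the basic theorem about them is that the defects disappear after a modification of the base. This is due to Claude Sabbah for proper maps of complex spaces (\cite{Sab83}) and to Fabrice Orgogozo for schemes (\cite{Org06}). The theory underlies the Künneth and Thom--Sebastiani theorems of \cite{Ill17} and the duality theorem of \cite{LZ19}. The work of David Hansen and Peter Scholze on relative perversity (\cite{HS23}) gives a sharper form: locally on an alteration of the base, a constructible complex on the generic fibre extends to a universally locally acyclic (ULA) complex.\\

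For the Zariski-constructible sheaves of Bhargav Bhatt and David Hansen (\cite{BH22}), Tong Zhou has developed nearby and vanishing cycles $\psi_f$, $\phi_f$ over a disc (\cite{Zho25a}). He points out the absence of a theory over bases of higher dimension, and offers the micro-hom of \cite{Zho25b} as a linear substitute. He calls a complex on $X\rightarrow S$ \underline{$\phi$-ULA} if its vanishing cycles are zero after base change along every map from a disc to $S$. He asks how this compares with the ULA condition of Laurent Fargues and Peter Scholze (\cite{FS21}), and whether the Künneth and Thom--Sebastiani theorems hold. When $S$ is a point, the first question is answered by a recent theorem of Tomoyuki Abe and Hongjie Yu (\cite[Theorem 2.3]{AY26}). The results for schemes do not apply directly, because a map of affinoid algebras is seldom of finite type. In this paper we construct the theory over general bases and answer both questions.\\

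Fix a complete, algebraically closed, non-trivially valued non-archimedean field $K$ of characteristic $0$ and residue characteristic $p\geq0$. The coefficient ring $\Lambda$ is $\FF_{\ell^r}$ or $\ZZ/\ell^r$, and $\ell$ may equal $p$ unless we say otherwise. In §\ref{sec_def}, we introduce a form of local acyclicity that makes sense for every $\ell$. In §\ref{sec_flat}, we prove the flattening theorem and deduce the criterion by discs. In §\ref{sec_nearby}, we define nearby cycles $\psi_t(\CF)\in D(X_s)$ for a classical point $s\in S$ and a geometric point $t$ of $\Spec\CO_{S,s}$. Their stalks at a classical point $x$ form a complex $\psi_{(x)}(\CF)$ on $\Spec\CO_{S,s}$. Products are treated in §\ref{sec_TS} and perversity in §\ref{sec_perv}.

The main theorem concerns maps without boundary (Definition \ref{def_boundary}). These include all proper maps, and every map has this property on a neighbourhood of any classical point of its source. A cover by local alterations is a finite family built from alterations and finite open covers (Definition \ref{def_cover}).

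\begin{theorem}[Theorem \ref{thm_flat}, Theorem \ref{thm_elementary}, Theorem \ref{thm_nearby}]\label{thm_main1}
Let $f:X\rightarrow S$ be a map without boundary, with $S$ reduced and quasi-compact. Let $\CF\in\Dzc(X)$, and let $X'\subseteq X$ be a quasi-compact open. There is a cover $\{S_i\rightarrow S\}$ by local alterations such that the pullback $\CF_i$ of $\CF$ to $X'\times_SS_i$ has the following properties:\\
(1) over a dense Zariski open of $S_i$, it is isomorphic to a Zariski-constructible complex which is $\phi$-ULA over all of $S_i$;\\
(2) every $\psi_t(\CF_i)$ is Zariski-constructible, every $\psi_{(x)}(\CF_i)$ is bounded and constructible, and both commute with arbitrary base change;\\
(3) if $\ell\neq p$, then $\psi_{(x)}(\CF_i)$ is the germ of the direct image of $\CF_i$ from any small enough ball around $x$. In particular, the cohomology of the Milnor fibres at $x$ varies Zariski-constructibly.
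\end{theorem}

The remaining results need no hypothesis on the boundary. Write $\Phi_f=\phi_f[-1]$.

\begin{theorem}[Theorem \ref{thm_discs}, Theorem \ref{thm_kunneth}, Theorem \ref{thm_TS}, Theorem \ref{thm_perv}]\label{thm_main2}
(1) Assume $\ell\neq p$. For any map $X\rightarrow S$ of rigid analytic varieties, a tor-finite $\CF\in\Dzc(X)$ is $\phi$-ULA if and only if it is ULA.\\
(2) Let $\Lambda$ be a field, $f_i:X_i\rightarrow\AAA^1$ be maps and $\CF_i\in\Dzc(X_i)$, for $i=1,2$. On $f_1^{-1}(0)\times f_2^{-1}(0)$ there are isomorphisms, commuting with monodromies,
\[
\psi_{f_1}\CF_1\boxtimes\psi_{f_2}\CF_2\isoto\psi(\CF_1\boxtimes_{\AAA^1}\CF_2),\qquad
\Phi_{f_1}\CF_1\boxtimes\Phi_{f_2}\CF_2\isoto\Phi_{f_1+f_2}(\CF_1\boxtimes\CF_2).
\]
(3) Let $\Lambda$ be a field. For any map $X\rightarrow S$, there is a unique t-structure on $\Dzc(X)$ for which restriction to each classical fibre, with its perverse t-structure, is t-exact.
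\end{theorem}

The proof of Theorem \ref{thm_main1}.1 is an induction on the relative dimension through fibrations in curves, as in \cite{dJ96} and \cite{Org06}. After local blow-ups of $S$, Weierstrass preparation makes the horizontal ramification locus of $\CF$ finite over the base $Y$ of such a fibration. Abhyankar's lemma removes the vertical ramification. Near the ramification locus, the sheaf then comes from a scheme of finite type over $\CO(Y)$, although the family need not be algebraic over $S$. The theorem of Hansen and Scholze, applied over $\CO(Y)$, lowers the relative dimension. Finally, the ULA extensions obtained on different opens of $X$ can be glued after a Kummer cover of $S$.

\begin{remark}
As in the local flattening theorems for coherent sheaves (\cite{HLT73}, \cite{Duc21}), one cannot in general avoid localising on the base. Osgood's map $(u,v)\mapsto(u,uv,uve^v)$, on a small open bidisc, has an image which meets every dense Zariski open of the unit polydisc in a surface. The constant sheaf has non-zero vanishing cycles along discs transverse to this surface, so no single alteration suffices.
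\end{remark}

\begin{question*}
(1) Does a single alteration suffice in Theorem \ref{thm_main1}.2 when $f$ is proper? For $f$ projective over an affinoid it does, by GAGA and \cite{Org06}. We do not prove this in general.\\
(2) For $\ell=p$, balls have infinite cohomology and Theorem \ref{thm_main1}.3 fails. Does it hold for the ind-system formed by all small balls?
\end{question*}

\section*{Conventions}

Rigid analytic varieties are adic spaces locally of finite type over $K$. We take them to be separated, which is harmless for Theorem \ref{thm_main2}. The closed disc of radius $r\in|K^\times|$ is $D(r)$, and $D=D(1)$. A map $T\rightarrow S$ is projective if $T$ is a closed subspace of some $\mathbf{P}^n_S$. Base change to $S'$ is denoted by a subscript. Functors are derived, and derived categories are $\infty$-categories. The category of locally bounded complexes with Zariski-constructible cohomology is $\Dzc(X)$. An object of it is zero if its stalks at classical points are zero. Since $\Lambda$ is self-injective, a tor-finite object of $D^{\geq a}$ has tor-amplitude in degrees $\geq a$. We use the following facts, which hold for all $\ell$.\\

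\noindent(Z1) Zariski-constructibility is local. It is preserved by pullbacks, by proper direct images, by $\otimes$ and $\RHom$ with tor-finite first argument, by $i^!$ for closed immersions $i$, and by $j_*j^*$ for Zariski-open immersions $j$. Proper base change holds (\cite[§3]{BH22}).\\
(Z2) Let $A$ be an affinoid algebra. On $A$-schemes of finite type, analytification of bounded constructible complexes commutes with inverse and direct images, $\otimes$ and $\RHom$. For a proper $A$-scheme $\CX$, it is an equivalence $D^b_c(\CX)\isoto\Dzc(\CX^{an})$ (\cite{Han20}, \cite[3.7, 3.16]{BH22}).\\
(Z3) For $X$ affinoid, $\Dzc(X)$ is generated as a thick subcategory by finite direct images of constant constructible sheaves (\cite[3.6]{BH22}).\\
(Z4) For $X$ quasi-compact, $R\Gamma(X,-)$ and the direct image from a Zariski open of $X$ have finite cohomological dimension on torsion sheaves (\cite[2.8.3]{Hub96}, \cite[proof of Lemma 5.3]{Zho25a}). In particular, $j_*j^*$ preserves tor-finiteness.

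\section{Definitions and basic properties}\label{sec_def}

This section sets up three notions of local acyclicity and proves the implications between them that do not require flattening. Throughout, $f:X\rightarrow S$ is a map of rigid analytic varieties.

Let $j:U\hookrightarrow S$ be a Zariski open with complement $i$. We use the same letters for their base changes. A complex $\CH$ is \underline{extended from $U$} if $\CH\isoto j_*j^*\CH$, or equivalently if $i^!\CH=0$.

\begin{definition}\label{def_ULA}
Let $\CF\in\Dzc(X)$.\\
(1) $\CF$ is \underline{$\phi$-ULA} if $\phi_{f_D}(\CF_D)=0$ for every map $D\rightarrow S$.\\
(2) $\CF$ is \underline{Z-ULA} if the following holds for every map $S'\rightarrow S$ and every Zariski open $U\subseteq S'$: whenever $\CH\in\Dzc(S')$ is tor-finite and extended from $U$, the complex $\CF_{S'}\otimes f_{S'}^*\CH$ is extended from $X_U$.\\
(3) Assume $\ell\neq p$ and $\CF$ is tor-finite. For $g:Y\rightarrow S$ and $\CE\in\Dzc(Y)$, put $\DD_{Y/S}\CE=\RHom(\CE,g^!\Lambda)$, and consider the natural map on $Y\times_SX$
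\[
c_\CE:\ p_1^*\DD_{Y/S}\CE\otimes p_2^*\CF\rightarrow\RHom(p_1^*\CE,p_2^!\CF).
\]
$\CF$ is \underline{ULA} if, locally on $X$ and $S$, the map $c_\CF$ is an isomorphism.
\end{definition}

For $p>0$, condition (3) is equivalent to \cite[Definition IV.2.1]{FS21}, by \cite[Theorem IV.2.23]{FS21}. It is the dualisability condition of \cite{LZ22}, and in this form it also makes sense for $p=0$ (see \cite[2.2]{AY26}). It is formally stable under base change, and it formally implies (\cite[IV.2.19, IV.2.25]{FS21})
\begin{equation}\label{eq_dual}
\CF\otimes f^*\CH\simeq\RHom(\DD_{X/S}\CF,f^!\CH)\qquad\text{for all }\CH\in D(S).
\end{equation}

\begin{lemma}\label{lem_basic}
(1) Z-ULA objects form a thick subcategory, stable under base change. The property is local on $X$ and $S$, and it suffices to check it near each classical point of $X$.\\
(2) Let $q:X\rightarrow Y$ be a map over $S$. If $\CG$ is Z-ULA over $Y$, and $\CE\in\Dzc(Y)$ is tor-finite and Z-ULA over $S$, then $\CG\otimes q^*\CE$ is Z-ULA over $S$.\\
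(3) Direct images under projective maps over $S$ preserve Z-ULA objects.\\
(4) Let $\Lambda$ be a field and $\CX\rightarrow\CY$ a map of schemes of finite type over an affinoid algebra. If $\CG\in D^b_c(\CX)$ is ULA over $\CY$, then $\CG^{an}$ is Z-ULA over $\CY^{an}$. Local systems on a variety smooth over $S$ are Z-ULA over $S$.\\
(5) A Z-ULA complex of $\FF_\ell$-modules is Z-ULA as a complex of $\ZZ/\ell^r$-modules.
\end{lemma}

\begin{proof}
(1) holds because $i^!(\CF_{S'}\otimes f_{S'}^*\CH)$ is Zariski-constructible. For (2), apply the definition twice. For (3), use proper base change, the projection formula, and the commutation of direct images with $j_*$.

(4) It suffices to test with an affinoid $S'\rightarrow\CY^{an}$. By (Z2), $U$ and $\CH$ come from $\Spec\CO(S')$, over which the pullback of $\CG$ is ULA. We conclude by (Z2) and the formula $\CG\otimes f^*j_*j^*\CH\isoto j_*j^*(\CG\otimes f^*\CH)$ for locally acyclic complexes on schemes (\cite[Th.\ finitude, Appendice, 2.10]{SGA4h}). For the last assertion, near a classical point a smooth $S$-variety is an open of $\AAA^n_S$, and a locally constant sheaf is constant.

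(5) We have $\CG\otimes_{\ZZ/\ell^r}f^*\CH\simeq\CG\otimes_{\FF_\ell}f^*(\CH\otimes\FF_\ell)$. For $\CH$ tor-finite, $\CH\otimes\FF_\ell\cong\RHom_{\ZZ/\ell^r}(\FF_\ell,\CH)$, and the latter functor commutes with $j_*$.
\end{proof}

\begin{lemma}\label{lem_descent}
Let $T\rightarrow S$ be projective and surjective. If $\CF_T$ is Z-ULA over $T$, then $\CF$ is Z-ULA over $S$.
\end{lemma}

\begin{proof}
The hypothesis is stable under base change. So we may take $S'=S$ in the definition, with $X$ and $S$ affinoid. Let $g_n:T_n\rightarrow S$ be the \v{C}ech nerve, and put $\CH^n=g_{n*}j_*j^*g_n^*\CH$. Then $\CF\otimes f^*\CH^n\simeq g_{n*}(\CF_{T_n}\otimes f_{T_n}^*j_*j^*g_n^*\CH)$ is extended from $X_U$.

By cohomological descent and the left t-exactness of $j_*$, the cone $C_m$ of the map from $\CH$ to the $m$-th partial totalisation of $\CH^\bullet$ lies in $D^{\geq m-c}$, with $c$ independent of $m$. It is also tor-finite. Hence $i^!(\CF\otimes f^*\CH)\simeq i^!(\CF\otimes f^*C_m)[-1]$ lies in $D^{\geq m-c'}$ for all $m$, and is zero.
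\end{proof}

\begin{lemma}\label{lem_rigid}
(1) Z-ULA implies $\phi$-ULA.\\
(2) Let $\CG$ be $\phi$-ULA and $U\subseteq S$ a dense Zariski open. An endomorphism of $\CG$ which is zero over $U$ is zero on all cohomology sheaves. In particular, $\CG_U=0$ implies $\CG=0$.
\end{lemma}

\begin{proof}
(1) We may assume $S=D$. Let $e_n$ be the $n$-th Kummer covering of the punctured disc. Then $\psi_f(\CF)=\varinjlim i^*j_*(j^*\CF\otimes f^*e_{n*}\Lambda)\simeq i^*\CF\otimes\varinjlim(j_*e_{n*}\Lambda)_0\simeq i^*\CF$.

(2) Let $s$ be a classical point. There is a map $D\rightarrow S$ sending $0$ to $s$ and the punctured disc into $U$: if $s\notin U$, normalise an integral curve through $s$ which meets $U$. The isomorphism $\CG|_{X_s}\isoto\psi_{f_D}(\CG_D)$ is functorial, and its target depends only on $\CG_U$.
\end{proof}

\begin{definition}
A \underline{standard base} is a smooth affinoid $S$ with functions $t_1,\dots,t_k$ such that, at each classical point, those $t_a$ which vanish are part of a regular system of parameters. We put $S^\times=\{t_1\cdots t_k\neq0\}$. Adjoining $m$-th roots of all the $t_a$ gives another standard base $S[m]$.
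\end{definition}

\begin{lemma}[extension of morphisms]\label{lem_extend}
Let $S$ be a standard base and $m=\ell^{rk}$. Let $\CF,\CG\in\Dzc(X)$, with $\CG$ Z-ULA. For every map $\alpha:\CF_{S^\times}\rightarrow\CG_{S^\times}$, the pullback of $\alpha$ extends to a map $\CF_{S[m]}\rightarrow\CG_{S[m]}$.
\end{lemma}

\begin{proof}
Let $j:S^\times\hookrightarrow S$ and $C_S=\cone(\Lambda\rightarrow j_*\Lambda)$. Near a classical point, $S-S^\times$ is a union of coordinate hyperplanes. So, by (Z2), $C_S$ lies in $D^{[1,k]}$, and its stalks are spanned by products of Kummer classes of the $t_a$. Therefore the map from the pullback of $C_S$ to $C_{S[\ell^r]}$ is zero on cohomology sheaves. A composite of $k$ maps between objects of $D^{[1,k]}$, each zero on cohomology, is zero. Thus the map from the pullback of $C_S$ to $C_{S[m]}$ is zero.

By adjunction, $\alpha$ gives a map $\CF\rightarrow j_*j^*\CG\simeq\CG\otimes f^*j_*\Lambda$. Pulling back, we get a map $\CF_{S[m]}\rightarrow\CG_{S[m]}\otimes f^*j_*\Lambda_{S[m]^\times}$ which restricts to $\alpha$ over $S[m]^\times$. Its composite with the map to $\CG_{S[m]}\otimes f^*C_{S[m]}$ is zero, so it lifts to $\CG_{S[m]}$.
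\end{proof}

The dévissage in the next proof is the one used in \cite{LZ22} for schemes, and in \cite[§2]{AY26} when $S$ is a point.

\begin{proposition}\label{prop_ULA}
Assume $\ell\neq p$. A tor-finite $\CF\in\Dzc(X)$ is Z-ULA if and only if it is ULA.
\end{proposition}

\begin{proof}
We may assume $X$ and $S$ are affinoid. If $\CF$ is ULA, then \eqref{eq_dual} gives $i^!(\CF\otimes f^*\CH)\simeq\RHom(i^*\DD_{X/S}\CF,f^!i^!\CH)$, also after any base change. So $\CF$ is Z-ULA.

Conversely, let $\CF$ be Z-ULA. We show that $c_\CE$ is an isomorphism for every affinoid $Y$ and every $\CE$. The formation of $c_\CE$ commutes with finite direct images in $Y$ (\cite[Corollary 1.7]{AY26}). By (Z3), we may thus assume that $\CE$ is constant. Resolving it by finite free modules, and using that $\CF$ is tor-finite, we may assume $\CE=\Lambda$. Choose a closed immersion $i:Y\hookrightarrow S'=D^N\times S$, with complement $j$. By Poincaré duality for $S'\rightarrow S$, the map $c_\Lambda$ is a twist and shift of
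\[
i^!(\CF_{S'}\otimes f_{S'}^*i_*i^!\Lambda)\rightarrow i^!\CF_{S'}.
\]
Its cone is $i^!(\CF_{S'}\otimes f_{S'}^*j_*\Lambda)=0$.
\end{proof}

\section{Flattening and the criterion by discs}\label{sec_flat}

We now prove the main theorem. Until Theorem \ref{thm_discs}, all bases are reduced and quasi-compact.

\begin{definition}\label{def_cover}
A map $S'\rightarrow S$ is \underline{generically étale} if it is étale on a dense Zariski open of $S'$. An \underline{alteration} is a projective, surjective, generically étale map. A \underline{cover by local alterations}, or simply a \underline{cover}, is a family obtained from $\{S\}$ by finitely many steps. Each step replaces one member either by an alteration of it, or by finitely many quasi-compact opens covering it.
\end{definition}

Generically étale maps are stable under composition, and they pull dense Zariski opens back to dense Zariski opens.

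\begin{lemma}\label{lem_covers}
(1) Let $\{S_i\}$ be a cover of $S$, and let $S'\rightarrow S$ be generically étale. Then $S'$ has a cover each member of which has a generically étale $S$-map to some $S_i$. In particular, two covers have a common refinement.\\
(2) Let $U\subseteq S$ be a dense Zariski open. Then $S$ has a cover by connected standard bases $S_i$ such that $S_i^\times$ maps into $U$.
\end{lemma}

\begin{proof}
(1) By induction it suffices to treat one step. Open covers pull back. An alteration $T\rightarrow S$ is finite étale over a dense Zariski open $U$, and we take the reduced Zariski closure of $T_U\times_SS'$ in $T\times_SS'$.

(2) Cover $S$ by affinoids, apply embedded resolution to their spectra (\cite{Tem18}), and cover the result by small affinoids.
\end{proof}

We record the input from the theory of schemes.

\begin{lemma}\label{lem_val}
Let $A$ be a noetherian domain, and $L$ an algebraic closure of its fraction field. Consider a property of $A$-schemes of finite type which passes from a scheme to every scheme over it. Suppose that each valuation ring $V\supseteq A$ of $L$ contains a finitely generated $A$-algebra with this property. Then there is a projective, surjective, generically finite map $\CY'\rightarrow\Spec A$, with $\CY'$ integral, such that $\CY'$ is covered by opens with this property.
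\end{lemma}

\begin{proof}
The Riemann--Zariski space of $L$ over $A$ is quasi-compact. So there are finitely many such algebras $A_i\subseteq L$ with every $V$ containing one of them. Let $\CY'$ be an integral projective $A$-scheme, with function field in $L$, which dominates a projective closure of each $\Spec A_i$. Every point of $\CY'$ is the centre of some $V$, so it lies over some $\Spec A_i$.
\end{proof}

\begin{theorem}[{\cite{HS23}}]\label{thm_HS}
Let $\Lambda$ be a field, $\CY$ an integral noetherian affine $\mathbf{Q}$-scheme, $\CX\rightarrow\CY$ a separated map of finite type, and $\CF\in D^b_c(\CX)$. There are $\pi:\CY'\rightarrow\CY$ as in Lemma \ref{lem_val}, a finite open cover $\{\CY'_i\}$ of $\CY'$, and complexes $\CG_i\in D^b_c(\CX_{\CY'_i})$, ULA over $\CY'_i$, which are isomorphic to the pullbacks of $\CF$ over a dense open of $\CY$.
\end{theorem}

\begin{proof}
Over a valuation ring with algebraically closed fraction field, every constructible complex on the generic fibre extends to a ULA complex (\cite[Theorem 4.1]{HS23}). A ULA complex over a filtered colimit of rings descends to a ULA complex at a finite stage (\cite[§3]{HS23}). Now apply Lemma \ref{lem_val}.
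\end{proof}

\begin{definition}
Let $X$ be a quasi-compact variety over $S$. We call $\CF\in\Dzc(X)$ \underline{flattenable} if there are a cover $\{S_i\}$, dense Zariski opens $U_i\subseteq S_i$, and complexes $\CG_i\in\Dzc(X_{S_i})$, Z-ULA over $S_i$, with $(\CG_i)_{U_i}\cong\CF_{U_i}$.
\end{definition}

This depends only on the restriction of $\CF$ over a dense Zariski open of $S$. By Lemma \ref{lem_covers}, it holds over $S$ if and only if it holds over each member of a cover. So in the proofs below we may ``pass to a cover'', that is, replace $S$ by each member of one.

\begin{lemma}\label{lem_flattenable}
(1) Flattenable objects form a thick subcategory of $\Dzc(X)$.\\
(2) Flattenability passes to quasi-compact opens of $X$, and can be checked on a finite cover of $X$ by such opens.\\
(3) It is preserved by projective direct images over $S$, and by restriction of scalars from $\FF_\ell$ to $\ZZ/\ell^r$.\\
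(4) Let $\Lambda$ be a field and $q:X\rightarrow Y$ a map of quasi-compact varieties over $S$. If $\CG$ is Z-ULA over $Y$ and $\CE\in\Dzc(Y)$ is flattenable, then $\CG\otimes q^*\CE$ is flattenable.
\end{lemma}

\begin{proof}
(1) Let $\CF_1\rightarrow\CF_2$ be a map of flattenable objects. By Lemma \ref{lem_covers}, we may assume that $S$ is standard, and that the $\CF_a$ agree over $S^\times$ with Z-ULA objects $\CG_a$. By Lemma \ref{lem_extend}, we may assume the map extends to $\CG_1\rightarrow\CG_2$. Its cone is Z-ULA, so $\cone(\CF_1\rightarrow\CF_2)$ is flattenable.

In the same way, we may assume that a given idempotent $e$ of $\CF_1$ extends to an endomorphism $\tilde e$ of $\CG_1$. By Lemma \ref{lem_rigid}, $\delta=\tilde e^2-\tilde e$ is zero on cohomology sheaves. As $\CG_1$ is bounded, $\delta$ is nilpotent. So the commutative ring $\Lambda[\tilde e]$ contains an idempotent congruent to $\tilde e$ modulo $\delta$. Its image is Z-ULA and agrees with the image of $e$ over $S^\times$.

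(2) Only the second assertion needs proof, and it suffices to treat $X=X_1\cup X_2$. We may assume that $S$ is standard and that $\CF|_{X_a}$ agrees over $S^\times$ with a Z-ULA object $\CG_a$. By Lemma \ref{lem_extend}, we may assume the resulting isomorphism over $S^\times$ extends to a map $\CG_1\rightarrow\CG_2$ on $X_1\cap X_2$. Its cone is zero by Lemma \ref{lem_rigid}. Gluing $\CG_1$ and $\CG_2$ along this map gives a Z-ULA object which agrees with $\CF$ over $S^\times$.

(3) and (4) follow from Lemma \ref{lem_basic}.
\end{proof}

We write $\BB^N$ for any closed polydisc whose radii are all greater than $1$. It may be shrunk during an argument.

\begin{definition}\label{def_boundary}
A map $f:X\rightarrow S$ is \underline{without boundary} if $S$ is covered by affinoid opens $S'$ with the following property: $X_{S'}$ is covered by opens of the form $W\cap(D^N\times S')$, where $W$ is an open of $X_{S'}$ with a closed immersion into $\BB^N\times S'$ over $S'$.
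\end{definition}

This is the condition in Kiehl's definition of properness, so it holds for proper maps (see \cite{Tem00}). It is stable under base change. Given any $f$ and a classical point $x$, embed an affinoid neighbourhood of $x$ in $D^N\times S'$, with $x$ over the origin. Its intersection with the open unit polydisc is without boundary over $S'$.

\begin{theorem}[flattening]\label{thm_flat}
Let $f:X\rightarrow S$ be without boundary and $\CF\in\Dzc(X)$. Then the restriction of $\CF$ to any quasi-compact open of $X$ is flattenable.
\end{theorem}

We need two lemmas. The first is a version of the preparation argument of \cite{DvdD88}; see \cite{Mar16} for its overconvergent form.

\begin{lemma}\label{lem_weierstrass}
Let $S$ be a smooth connected affinoid, $N\geq1$, and $0\neq g\in\CO(\BB^N\times S)$. There is a cover of $S$ by affinoids $S'$ with the following property. After a polynomial change of the coordinates $T_1,\dots,T_N$ preserving $D^N$, and after shrinking $\BB^N=\BB^{N-1}\times\BB^1$, we have
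\[
g=a\cdot u\cdot P\quad\text{on }\BB^N\times S'.
\]
Here $a\in\CO(S')$ is a non-zero-divisor, $u$ is a unit, and $P\in\CO(\BB^{N-1}\times S')[T_N]$ is monic. Moreover, for small $\epsilon$, the subset $\{|P|\leq\epsilon\}$ of $\BB^{N-1}\times\AAA^1\times S'$ lies in $\BB^N\times S'$.
\end{lemma}

\begin{proof}
Blow up the ideal generated by the coefficients of $g$. Cover the blow-up by affinoids $\Spa(A)$ on which this ideal is generated by a non-zero-divisor $a$. Multiplication by $a$ is a closed embedding of $A$ into itself. So $g=ah$, where $h$ converges on $\BB^N$ and its coefficients generate the unit ideal.

Let $s$ be a point of the Berkovich spectrum $\mathcal{M}(A)$. The specialisation $h(s)$ is non-zero. By \cite[5.2.4]{BGR84}, a substitution $T_b\mapsto T_b+T_N^{c_b}$, for $b<N$, makes it $T_N$-distinguished of some degree $e$ on the unit polydisc. After this substitution, $h$ still converges on a polydisc of some radius $r_0>1$. Write $h=\sum h_{\nu,k}T'^{\nu}T_N^k$, with $T'=(T_1,\dots,T_{N-1})$, and put $c=h_{0,e}$. For $(\nu,k)\neq(0,e)$ we have $|h_{\nu,k}(s)|\leq|c(s)|$, with strict inequality if $k\geq e$.

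For all but finitely many indices, $\|h_{\nu,k}\|r_0^{|\nu|+k}<|c(s)|/2$. Choose $\rho>1$ close to $1$, and then $\rho'>1$ much closer to $1$, both in $|K^\times|$. Then
\[
|h_{\nu,k}|\,\rho'^{|\nu|}\rho^k<|c|\,\rho^e\qquad\text{for all }(\nu,k)\neq(0,e)
\]
holds at $s$. Finitely many of these inequalities, together with $|c|>|c(s)|/2$, imply the others. So they hold on a rational domain $S'$ which is a neighbourhood of $s$ in $\mathcal{M}(A)$. By compactness, finitely many such $S'$ cover $\Spa(A)$.

On $D(\rho')^{N-1}\times D(\rho)\times S'$, the supremum norm of $h/c-T_N^e$ is less than $\rho^e$. Weierstrass division of $T_N^e$ by $h/c$ gives $h=uP$, with $P$ monic of degree $e$ and $\|P-T_N^e\|<\rho^e$. Where $|T_N|\geq\rho$ we have $|P|\geq\rho^e$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem_algebraise}
Let $Y=\Spa(B)$ be a smooth affinoid and $P\in B[T]$ a monic polynomial. Put $W_\epsilon=\{|P|\leq\epsilon\}\subseteq\AAA^1_Y$. Let $X\rightarrow W_\eta$ be the normalisation of $W_\eta$ in a finite étale $\CO(W_\eta)[1/P]$-algebra. Let $\CF$ be the extension by zero to $X$ of a locally constant constructible sheaf on $\Spec\CO(X)[1/P]$. Then, for small $\epsilon$, there are an affine $B$-scheme $\CX$ of finite type and an open immersion $X_{W_\epsilon}\hookrightarrow\CX^{an}$ over $Y$, such that $\CF_{W_\epsilon}$ is the pullback of a constructible sheaf on $\CX$.
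\end{lemma}

\begin{proof}
Let $R^h$ be the henselisation of $B[T]$ along $P$, and let $R^\dagger=\varinjlim_\epsilon\CO(W_\epsilon)$. We have $\CO(W_\epsilon)=B\langle z/\epsilon\rangle[T]/(P-z)$. The ring $\varinjlim B\langle z/\epsilon\rangle$ is henselian along $z$ by Newton's method, since the norm of any multiple of $z$ tends to $0$ with $\epsilon$. As $R^\dagger$ is finite free over it, $R^\dagger$ is henselian along the non-zero-divisor $P$. Moreover $R^\dagger/P^n=B[T]/P^n$. So there is a map $R^h\rightarrow R^\dagger$, and it is an isomorphism on $P$-adic completions.

We use the following theorem of Elkik and Gabber--Ramero (\cite[5.4.53]{GR03}): if a ring $R$ is henselian along a non-zero-divisor $P$, then finite étale algebras over $R[1/P]$ and over $\widehat R[1/P]$ form equivalent categories. Hence they do so over $R^h[1/P]$ and $R^\dagger[1/P]$. The given covering and the sheaf on it, viewed as a finite étale scheme in $\Lambda$-modules, therefore descend to $R_1[1/P]$ for some étale $B[T]$-algebra $R_1\rightarrow R^h$. For small $\epsilon$, the map $R_1\rightarrow R^\dagger$ and these identifications are defined over $\CO(W_\epsilon)$.

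The resulting map $W_\epsilon\rightarrow(\Spec R_1)^{an}$ is a local section of an étale map, hence an open immersion. Let $\CX$ be the normalisation of $\Spec R_1$ in the descended covering. Analytification preserves normality, so $\CX^{an}$ restricts to $X$ over $W_\epsilon$. Finally, extend the descended sheaf by zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_flat}]
By Lemma \ref{lem_covers}.2 and Lemma \ref{lem_flattenable}.2, it suffices to prove the following for all $n\geq-1$.
\begin{quote}
$(\mathrm{F}_n)$ Let $S$ be of pure dimension $d$, let $X$ be finite over $\BB^N\times S$, and let $X^\circ\subseteq X$ be the preimage of $D^N\times S$. Suppose $\dim X_U\leq d+n$ for some dense Zariski open $U\subseteq S$. Then $\CF|_{X^\circ}$ is flattenable for every $\CF\in\Dzc(X)$.
\end{quote}
The hypothesis is preserved on passing to a cover. We argue by induction on $n$, and for fixed $n$ by induction on $N$. By Lemma \ref{lem_flattenable}, we may assume that $\Lambda$ is a field and $\CF$ is a sheaf. We may also assume that $S$ is a smooth connected affinoid and $X$ is reduced. If $N<n$, then $(\mathrm{F}_{n-1})$ applies.\\

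\noindent\underline{Step 1}: the case $N>n$. The image of $X$ is a proper Zariski-closed subset of $\BB^N\times S$, so it lies in $V(g)$ for some $g\neq0$. If $N=0$, then $\CF$ vanishes over a dense Zariski open and we are done. Otherwise, pass to a cover and write $g=auP$ as in Lemma \ref{lem_weierstrass}. Over $\{a\neq0\}$, the sheaf $\CF$ is supported on $X\cap V(P)$. This space is finite over $\BB^{N-1}\times S$, and its intersection with $X^\circ$ is a quasi-compact open lying over $D^{N-1}\times S$. We conclude by induction on $N$.\\

\noindent\underline{Step 2}: algebraic families. Assume $n\geq1$, and put $Y=\BB^{n-1}\times S$ and $Y^\circ=D^{n-1}\times S$.\\

\noindent\underline{Claim}. Let $q:\CX\rightarrow\Spec\CO(Y)$ be affine of finite type, and let $X_1\subseteq\CX^{an}$ be a quasi-compact open lying over $Y^\circ$. Then $\CE^{an}|_{X_1}$ is flattenable over $S$ for every $\CE\in D^b_c(\CX)$.\\

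\noindent\underline{Proof}. We use noetherian induction on a closed subset of $\Spec\CO(Y)$ over which $\CE$ is supported. It thus suffices to show the following, for every integral closed subscheme $\CY$. For every small enough dense open $\CU\subseteq\CY$, with immersion $v:\CU\rightarrow\Spec\CO(Y)$, the complex $\CE\otimes q^*v_!\Lambda$ is flattenable on $X_1$.

Apply Theorem \ref{thm_HS} to $\CE_\CY$, obtaining $\pi:\CY'\rightarrow\CY$, $\CY'_i$ and $\CG_i$. Take $\CU$ so small that $\pi$ is finite étale over it, and each $\CG_i$ agrees with $\pi^*\CE$ over it. Let $v':\pi^{-1}\CU\hookrightarrow\CY'$, and let $\CL$ be any locally constant constructible sheaf on $\pi^{-1}\CU$.

The space $Y'=\CY'^{an}$ is closed in some $\mathbf{P}^M\times Y$ and has dimension at most $d+n-1$. The standard unit polydiscs covering $\mathbf{P}^M$ extend to larger ones. So $(\mathrm{F}_{n-1})$ and Lemma \ref{lem_flattenable}.2 show that $v'_!\CL$ is flattenable on $Y'\times_YY^\circ$. Over $\CY'_i$ we have
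\[
\pi^*\CE\otimes q^*v'_!\CL\cong\CG_i\otimes q^*v'_!\CL,
\]
and $\CG_i^{an}$ is Z-ULA over $Y'$ by Lemma \ref{lem_basic}. Hence the left side is flattenable on $X_1\times_YY'$, by parts (2) and (4) of Lemma \ref{lem_flattenable}. Pushing forward along $\pi$, we find that $\CE\otimes q^*v_!\pi_*\CL$ is flattenable on $X_1$.

It remains to see that $\Lambda_\CU$ lies in the thick subcategory generated by the sheaves $\pi_*\CL$. Every local system $\CL_0$ on $\CU$ embeds in $\pi_*\pi^*\CL_0$. So for each $m\geq1$ there is an exact sequence of local systems
\[
0\rightarrow\Lambda\rightarrow\pi_*\CL^0\rightarrow\cdots\rightarrow\pi_*\CL^m\rightarrow Q\rightarrow0.
\]
By (Z2) and (Z4), $\mathrm{Ext}^{m+1}(Q,\Lambda)=H^{m+1}(\CU,Q^\vee)$ vanishes once $m$ exceeds a bound independent of $Q$. Then $\Lambda$ is a summand of the complex $[\pi_*\CL^0\rightarrow\cdots\rightarrow\pi_*\CL^m]$. The Claim follows from Lemma \ref{lem_flattenable}.1.\\

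\noindent\underline{Step 3}: the case $N=n\geq0$. Put $R=\CO(\BB^n\times S)$. By (Z2), $\CF$ comes from $\Spec\CO(X)$. Choose $0\neq g\in R$ such that $\CO(X)[1/g]$ is finite étale over $R[1/g]$ and $\CF$ is locally constant on its spectrum. Pass to a cover and write $g=auP$ as in Lemma \ref{lem_weierstrass}; if $n=0$, take $a=g$ and $u=P=1$. By Lemma \ref{lem_covers}.2, we may assume $S$ is standard and $a$ is invertible on $S^\times$. We continue to write $R$ for $\CO(\BB^n\times S)$, and put $t=t_1\cdots t_k$.

The covering and the sheaf are now étale over the complement of the normal crossings divisor $V(t)$ in the regular $\mathbf{Q}$-scheme $\Spec R[1/P]$. By Abhyankar's lemma (\cite[XIII, 5.2]{SGA1}), after replacing $S$ by a suitable $S[m]$, both extend to finite étale objects over $R[1/P]$. Let $\tilde X$ be the normalisation of $\BB^n\times S$ in the extended covering. Let $\tilde\CF$ be the extended sheaf on $\{P\neq0\}$, prolonged by zero to $\tilde X$. Since $\CO(X)$ is integral over $R$, there is a finite map $\nu:\tilde X\rightarrow X$, which is an isomorphism over $\{tP\neq0\}$.

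Over $S^\times$, the kernel of $\CF\rightarrow\CF|_{V(P)}$ is isomorphic to $\nu_*\tilde\CF$. The space $X\cap V(P)$ has dimension at most $d+n-1$, so $\CF|_{V(P)}$ is flattenable on $X^\circ$ by $(\mathrm{F}_{n-1})$. It therefore suffices to show that $\tilde\CF$ is flattenable on $\tilde X^\circ$.

On $\tilde X^\circ\cap\{|P|\geq\epsilon\}$, the sheaf $\tilde\CF$ is a local system on a variety smooth over $S$, so it is Z-ULA. This settles the case $n=0$. For $n\geq1$ and $\epsilon$ small, $\tilde\CF$ is flattenable on $\tilde X^\circ\cap\{|P|\leq\epsilon\}$ by Lemma \ref{lem_algebraise} and the Claim. We conclude by Lemma \ref{lem_flattenable}.2.
\end{proof}

\begin{theorem}[criterion by discs]\label{thm_discs}
Let $f:X\rightarrow S$ be any map of rigid analytic varieties, and $\CF\in\Dzc(X)$. Then $\CF$ is $\phi$-ULA if and only if it is Z-ULA. If $\ell\neq p$ and $\CF$ is tor-finite, both are equivalent to $\CF$ being ULA.
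\end{theorem}

\begin{proof}
By Lemma \ref{lem_rigid}.1 and Proposition \ref{prop_ULA}, it remains to show that a $\phi$-ULA object $\CF$ is Z-ULA. This can be checked near a classical point of $X$, and with $S$ a reduced affinoid. By Theorem \ref{thm_flat} and the paragraph before it, we may assume $X$ is affinoid and $\CF$ is flattenable.

By Lemma \ref{lem_covers}.2 and Lemma \ref{lem_extend}, there are a cover $\{S_i\}$ and maps $\CF_{S_i}\rightarrow\CG_i$, with $\CG_i$ Z-ULA, which are isomorphisms over dense Zariski opens. Their cones are $\phi$-ULA, hence zero by Lemma \ref{lem_rigid}.2. So each $\CF_{S_i}$ is Z-ULA. This property descends along each step of the cover, by Lemma \ref{lem_basic}.1 and Lemma \ref{lem_descent}.
\end{proof}

\section{Nearby cycles, finiteness and Milnor fibres}\label{sec_nearby}

Here we define nearby cycles over a general base and prove the rest of Theorem \ref{thm_main1}. From now on $\Lambda$ is a field. This suffices for parts (2) and (3) of that theorem: they are stable under cones and under restriction of scalars, and a sheaf of $\ZZ/\ell^r$-modules is a finite extension of sheaves of $\FF_\ell$-modules.

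For a classical point $s\in S$, let $S_{(s)}=\Spec\CO_{S,s}$. This strictly local noetherian scheme is the limit of the schemes $\Spec\CO(S')$, for $S'$ running over affinoid neighbourhoods of $s$. By (Z2), each $\CH\in\Dzc(S)$ has a germ $\CH_{(s)}\in D^b_c(S_{(s)})$, and $D^b_c(S_{(s)})$ is the category of all such germs. We write $\CH_t$ for the stalk of $\CH_{(s)}$ at a geometric point $t$.

\begin{definition}[nearby cycles]\label{def_nearby}
Let $f:X\rightarrow S$ be a map, $\CF\in\Dzc(X)$, $s\in S$ a classical point, and $t$ a geometric point of $S_{(s)}$. Consider the pairs $(S',W)$, where $S'$ is an affinoid neighbourhood of $s$, and $W$ is an affine étale $\CO(S')$-scheme with a lift of $t$. Let $j_W:X\times_SW^{an}\rightarrow X_{S'}$ be the projection. The \underline{nearby cycle at $t$} is
\[
\psi_t(\CF)=\varinjlim_{(S',W)}(j_{W*}j_W^*\CF)|_{X_s}\in D(X_s).
\]
For a classical point $x\in X_s$, let $f_{(x)}:X_{(x)}\rightarrow S_{(s)}$ be the induced map. The \underline{local nearby cycle at $x$} is $\psi_{(x)}(\CF)=f_{(x)*}\CF_{(x)}\in D^+(S_{(s)})$.
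\end{definition}

By (Z2), the stalk of $j_{W*}j_W^*\CF$ at $x$ is the cohomology of $\CF_{(x)}$ on the pullback of $W$ to $X_{(x)}$. Therefore
\begin{equation}\label{eq_stalk}
\psi_t(\CF)_x\simeq\psi_{(x)}(\CF)_t\simeq R\Gamma(X_{(x)}\times_{S_{(s)}}S_{(t)},\CF_{(x)}),
\end{equation}
where $S_{(t)}$ is the strict localisation at $t$. This is the formula for the stalks of Deligne's nearby cycles. If $S=\AAA^1$, $s=0$ and $t$ is generic, the Kummer coverings are cofinal among the $W$, and $\psi_t$ is the functor $\psi_f$ of \cite[Definition 2.1]{Zho25a}.

Let $g:T\rightarrow S$ be a map, $z\in T$ a classical point over $s$, and $t'$ a geometric point of $T_{(z)}$ with image $t$. Pulling back the pairs $(S',W)$ gives \underline{base change maps}
\begin{equation}\label{eq_bc}
\psi_t(\CF)\rightarrow\psi_{t'}(\CF_T),\qquad g_{(z)}^*\psi_{(x)}(\CF)\rightarrow\psi_{((x,z))}(\CF_T).
\end{equation}
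Here and below we identify the fibre $X_z$ of $X_T$ with $X_s$.

\begin{lemma}\label{lem_formula}
Let $e:T\rightarrow S$ be finite, with a single point $z$ over $s$. Let $\CG\in\Dzc(X_T)$ be Z-ULA over $T$, let $\CH\in\Dzc(T)$, and put $\CF=e_*(\CG\otimes f_T^*\CH)$. Then the natural maps
\[
\CG|_{X_z}\otimes(e_*\CH)_t\rightarrow\psi_t(\CF),\qquad\CG_{x,z}\otimes(e_*\CH)_{(s)}\rightarrow\psi_{(x)}(\CF)
\]
are isomorphisms, where $\CG_{x,z}$ is the stalk at $(x,z)$.
\end{lemma}

\begin{proof}
By Zariski's main theorem, $j_W$ is the base change of a Zariski-open immersion followed by a finite map. Definition \ref{def_ULA}.2 and the projection formula for finite maps give
\[
e_*(\CG\otimes f_T^*j_{W*}j_W^*\CH)\isoto j_{W*}j_W^*\CF.
\]
Restrict to $X_s$ and pass to the colimit. By \eqref{eq_stalk} for the identity of $S$, the colimit of the complexes $(j_{W*}j_W^*\CH)_z$ is $(e_*\CH)_t$. This proves the first assertion.

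The second map is induced, by adjunction, by the canonical map from the constant complex $\CG_{x,z}$ to the germ of $\CG$ at $(x,z)$. By \eqref{eq_stalk}, its stalk at $t$ is the stalk at $x$ of the first map.
\end{proof}

\begin{definition}
A complex on $X$ is \underline{elementary} over $S$ if it lies in the triangulated subcategory generated by the complexes $e_*(\CG\otimes f_Z^*\CH)$. Here $e:Z\hookrightarrow S$ is a closed immersion, $\CG\in\Dzc(X_Z)$ is Z-ULA over $Z$, and $\CH\in\Dzc(Z)$.
\end{definition}

Elementary complexes are stable under base change, and under direct image along closed immersions of bases. To produce them, we must lift covers from closed subspaces, as Orgogozo does for schemes. An \underline{h-cover} is defined as in Definition \ref{def_cover}, but with all projective surjections in place of alterations. Unlike covers, h-covers pull back along any map.

\begin{lemma}\label{lem_lift}
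Let $S$ be reduced and quasi-compact, $Z\subseteq S$ a Zariski-closed subspace, and $\{Z_a\}$ an h-cover of $Z$. There is a cover $\{S_i\}$ of $S$ such that each non-empty $(S_i\times_SZ)_{red}\rightarrow Z$ factors through some $Z_a$.
\end{lemma}

\begin{proof}
By induction on the number of steps, and by pulling back the later steps, it suffices to treat one step. If the $Z_a$ are opens, write $Z_a=Z\cap S_a$ with $S_a$ a quasi-compact open of $S$. The complement of $\bigcup S_a$ is quasi-compact, and we cover it by finitely many quasi-compact opens disjoint from $Z$.

Let $Z'\rightarrow Z$ be a projective surjection. We may assume $S=\Spa(A)$ with $A$ a domain, and $Z=V(I)$. By GAGA, $Z'$ comes from a projective $A/I$-scheme $\mathcal{Z}'$. Let $V$ be as in Lemma \ref{lem_val}. Then $(V/IV)_{red}$ is either zero or a valuation ring with algebraically closed fraction field, so its spectrum lifts to $\mathcal{Z}'$. By finite presentation, the same is true of $(A'/IA')_{red}$ for some finitely generated subalgebra $A'\subseteq V$. Apply Lemma \ref{lem_val}, analytify, and refine the open cover by finitely many quasi-compact opens.
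\end{proof}

\begin{theorem}\label{thm_elementary}
In the situation of Theorem \ref{thm_main1}, there is a cover $\{S_i\}$ such that each $\CF_i$ is elementary over $S_i$.
\end{theorem}

\begin{proof}
We use induction on $\dim S$. By Theorem \ref{thm_flat}, we may assume that $\CF|_{X'}$ agrees with a Z-ULA object $\CG$ over a dense Zariski open $j:U\hookrightarrow S$. Let $i:Z\hookrightarrow S$ be the reduced complement. On $X'$ there is a distinguished triangle
\[
\CG\otimes f^*j_!\Lambda\rightarrow\CF\rightarrow i_*\CF_Z\rightarrow.
\]
The first term is elementary. By induction, $\CF_Z|_{X'_Z}$ becomes elementary over a cover of $Z$. By Lemma \ref{lem_lift}, the third term then becomes elementary over a cover of $S$.
\end{proof}

\begin{theorem}\label{thm_nearby}
Let $\CF$ be elementary over $S$, and let $s$, $t$, $x$ be as in Definition \ref{def_nearby}.\\
(1) $\psi_t(\CF)\in\Dzc(X_s)$ and $\psi_{(x)}(\CF)\in D^b_c(S_{(s)})$. The maps \eqref{eq_bc} are isomorphisms.\\
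(2) There is a map $D\rightarrow S$, sending $0$ to $s$, such that $\psi_t(\CF)\cong\psi_{f_D}(\CF_D)$.\\
(3) Assume $\ell\neq p$, and let $X$ and $S$ be affinoid. Let $g_1,\dots,g_m\in\CO(X)$ have $x$ as their only common zero on $X_s$, and put $B_\epsilon=\{|g_a|\leq\epsilon\text{ for all }a\}$. For all small $\epsilon\in|K^\times|$, the complex $(f|_{B_\epsilon})_*\CF$ is Zariski-constructible near $s$, and its germ at $s$ is canonically isomorphic to $\psi_{(x)}(\CF)$. Its stalk at a classical point $b$ is the cohomology of the Milnor fibre $B_\epsilon\cap X_b$.
\end{theorem}

\begin{proof}
The complex $\CF$ is built from finitely many generators $e_*(\CG\otimes f_Z^*\CH)$. Those with $s\notin Z$ vanish over a neighbourhood of $s$.

(1) For a generator, this follows from Lemma \ref{lem_formula}, applied before and after base change. The assertions are stable under cones.

(2) If $t$ lies over the closed point, take the constant map. Otherwise, the closure of the image of $t$ has a dense open on which all the germs $(e_*\CH)_{(s)}$ are lisse. This open contains a point whose closure has dimension one. Choose a geometric point $t_1$ over it, and a specialisation from $t$ to $t_1$. The induced map $\psi_{t_1}(\CF)\rightarrow\psi_t(\CF)$ is an isomorphism by Lemma \ref{lem_formula}. The closure of $t_1$ is the germ of a curve, whose normalisation is the germ of a disc. Now apply (1).

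(3) The last assertion is quasi-compact base change (\cite[4.1.1]{Hub96}). Write $h=f|_{B_\epsilon}$. If $h_*\CF$ is Zariski-constructible near $s$, the counit $h^*h_*\CF\rightarrow\CF$ induces a map $(h_*\CF)_{(s)}\rightarrow\psi_{(x)}(\CF)$. So the remaining assertions are stable under cones, and we may assume $\CF=\CG\otimes f^*\CH$ with $Z=S$.

By Proposition \ref{prop_ULA}, $\CG$ is ULA. Put $M=h_!\DD_{B_\epsilon/S}\CG$. By \eqref{eq_dual},
\[
h_*(\CG\otimes h^*\CH')\simeq\RHom(M,\CH')\qquad\text{for all }\CH'\in D(S).
\]
The left side and $R\Gamma(S,-)$ commute with direct sums, by quasi-compactness and (Z4). So $M$ is compact. Hence it lies in the thick subcategory generated by the compact generators $w_!\Lambda$, for $w:V\rightarrow S$ étale with $V$ affinoid. Each such $w$ is finite étale over a neighbourhood of the classical point $s$. Thus $M$ is lisse near $s$.

It follows that, near $s$, the complex $h_*\CG$ is lisse and $h_*\CF$ is Zariski-constructible. The map $h_*\CG\otimes\CH\rightarrow h_*\CF$ is an isomorphism on classical stalks, hence an isomorphism near $s$. So $(h_*\CF)_{(s)}\simeq R\Gamma(B_\epsilon\cap X_s,\CG)\otimes\CH_{(s)}$. For small $\epsilon$, Huber's theorem on tubes gives $R\Gamma(B_\epsilon\cap X_s,\CG)\isoto\CG_x$ (\cite[3.6]{Hub98}; see \cite[Remark 3.7]{Zho25a}). The map to $\psi_{(x)}(\CF)$ is then the isomorphism of Lemma \ref{lem_formula}.
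\end{proof}

\section{The Künneth formula and the Thom--Sebastiani theorem}\label{sec_TS}

In this section, $\Lambda$ is a field and $\ell$ is arbitrary. Fix maps $f_i:X_i\rightarrow\AAA^1$ and complexes $\CF_i\in\Dzc(X_i)$, for $i=1,2$. Put $Z=f_1^{-1}(0)\times f_2^{-1}(0)$. As in Deligne's approach, carried out for schemes in \cite{Ill17}, we pass through a Künneth formula over $\AAA^2$.

\begin{theorem}[Künneth formula]\label{thm_kunneth}
(1) The natural map $\psi_{f_1}\CF_1\boxtimes\psi_{f_2}\CF_2\rightarrow\psi(\CF_1\boxtimes_{\AAA^1}\CF_2)$ on $Z$ is an isomorphism. The target is formed for $X_1\times_{\AAA^1}X_2\rightarrow\AAA^1$.\\
(2) For every classical point $x=(x_1,x_2)\in Z$, the natural map
\[
\psi_{(x_1)}(\CF_1)\boxtimes\psi_{(x_2)}(\CF_2)\rightarrow\psi_{(x)}(\CF_1\boxtimes\CF_2)
\]
on $\AAA^2_{(0)}$ is an isomorphism. The target is formed for $f_1\times f_2$.
\end{theorem}

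\begin{proof}
Both sides of (1) are Zariski-constructible (\cite[Proposition 3.1]{Zho25a}). So both assertions can be checked near a classical point $x$, where Theorem \ref{thm_elementary} applies to each $f_i$. Near a point over $0$, the normalisation of a member of a cover of the disc is given by $u\mapsto u^n$ in a suitable coordinate. After shrinking, we may therefore assume that $f_i$ maps to a disc, and that $\CF_i$ becomes elementary over such a finite covering of this disc.

Resolve $\CF_i$ by the direct images of its pullbacks to the \v{C}ech nerve of this covering. All four functors in the statement are exact in each variable, and send $D^{\geq a}\times D^{\geq b}$ into $D^{\geq a+b}$. Approximating by partial totalisations as in Lemma \ref{lem_descent}, we may assume $\CF_i=e_{i*}(\CG_i\otimes f_i^*\CH_i)$. Here $e_i$ is a finite map from some $T_i$ to the disc, with a single point over $0$, and $\CG_i$ is Z-ULA over $T_i$.

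By Lemma \ref{lem_basic}, $\CG_1\boxtimes\CG_2$ is Z-ULA over $T_1\times T_2$, and so is its restriction over $T_1\times_{\AAA^1}T_2$. The maps in Lemma \ref{lem_formula} are compatible with products. They identify both sides of (2) with the tensor product of the stalks of $\CG_1$ and $\CG_2$ with the germ of $e_{1*}\CH_1\boxtimes e_{2*}\CH_2$. In the same way, they identify both sides of (1) with $(\CG_1\boxtimes\CG_2)|_Z\otimes(e_{1*}\CH_1)_t\otimes(e_{2*}\CH_2)_t$, for $t$ generic.
\end{proof}

Let $j:\Gm\hookrightarrow\AAA^1$, and let $e_n$ be the $n$-th Kummer covering of $\Gm$. Define $\CP_n=\cone(j_!e_{n*}\Lambda\rightarrow\Lambda)$ using the trace. It is perverse, being the kernel of the surjection $j_!e_{n*}\Lambda[1]\rightarrow\Lambda[1]$ of perverse sheaves. The traces make $(\CP_n)$ a projective system with an action of $\mu=\hat\ZZ(1)$. For any $f:X\rightarrow\AAA^1$, adjunction gives
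\begin{equation}\label{eq_corep}
\Phi_f(\CF)\simeq\varinjlim_n\RHom(f^*\CP_n,\CF)|_{f^{-1}(0)},
\end{equation}
and the monodromy is induced by the action on $\CP_n$.

Let $a:\AAA^2\rightarrow\AAA^1$ be the sum, and write $\Phi$ for $\Phi_{id}$. A map of pro-objects $\Delta:(a^*\CP_n)\rightarrow(\CP_n\boxtimes\CP_n)$ of germs at $0\in\AAA^2$ gives a map
\[
\tau_\Delta:\ \Phi_{f_1}\CF_1\boxtimes\Phi_{f_2}\CF_2\rightarrow\Phi_{f_1+f_2}(\CF_1\boxtimes\CF_2)|_Z.
\]
Namely, take external products in \eqref{eq_corep} and compose with $(f_1\times f_2)^*\Delta$.

\begin{lemma}\label{lem_coproduct}
There is a $\Delta$, commuting with every element of $\mu$, such that $\tau_\Delta$ is an isomorphism when $f_1$ and $f_2$ are the identity of a neighbourhood of $0\in\AAA^1$.
\end{lemma}

\begin{proof}
Germs of perverse sheaves at $0\in\AAA^1$ are equivalent to perverse sheaves on $\AAA^1_{\overline{\mathbf{Q}}}$ which are lisse on $\Gm$. Algebraic vanishing cycles commute with extension of the algebraically closed base field, with complex analytification (\cite[XIV]{SGA7}), and with rigid analytification (\cite[Lemma 2.13]{Zho25a}). So the complex Thom--Sebastiani theorem (\cite{Mas01}) gives, for perverse germs $\CH_1$ and $\CH_2$, an isomorphism
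\[
\theta:\Phi(\CH_1)\otimes\Phi(\CH_2)\isoto\Phi_a(\CH_1\boxtimes\CH_2)_0.
\]
It is natural and commutes with monodromies, and both sides lie in degree $0$.

Let $u_n\in\Phi(\CP_n)$ be the class of the identity under \eqref{eq_corep}. Put
\[
\Delta_n=\theta(u_n\otimes u_n)\in\varinjlim_m\mathrm{Hom}(a^*\CP_m,\CP_n\boxtimes\CP_n),
\]
with Hom taken between germs. By naturality of $\theta$, the $\Delta_n$ are compatible. The corresponding mapping spaces are discrete, as $\Phi_a(\CP_n\boxtimes\CP_n)_0$ lies in degree $0$. So the $\Delta_n$ define a map $\Delta$ of pro-objects. For $\sigma\in\mu$, the monodromy of $u_n$ is its image under $\Phi(\sigma)$. The two properties of $\theta$ then give $\Delta\circ a^*\sigma=(\sigma\boxtimes\sigma)\circ\Delta$.

Every element of $\Phi(\CH_i)$ is the image of $u_n$ under a map $\CP_n\rightarrow\CH_i$, for $n$ sufficiently divisible. Hence $\tau_\Delta=\theta$ on perverse germs. These generate all constructible germs under shifts and cones.
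\end{proof}

\begin{theorem}[Thom--Sebastiani]\label{thm_TS}
For $\Delta$ as in Lemma \ref{lem_coproduct}, the map $\tau_\Delta$ is an isomorphism for all $f_i$ and $\CF_i$, and it commutes with monodromies.
\end{theorem}

\begin{proof}
The second assertion holds because $\Delta$ commutes with $\mu$. Both sides are Zariski-constructible, so it suffices to consider the stalk at a classical point $x=(x_1,x_2)$. Put $\CH_i=\psi_{(x_i)}(\CF_i)$. This complex on a trait is bounded and constructible, since its stalks are $(\CF_i)_{x_i}$ and $\psi_{f_i}(\CF_i)_{x_i}$.

For any map $f$, any $\CF$, and any constructible germ $\CP$ on the base, (Z2) and adjunction give $\RHom(f^*\CP,\CF)_x\simeq R\mathrm{Hom}(\CP,\psi_{(x)}\CF)$. Under these identifications, the stalk of $\tau_\Delta$ is the composite
\[
\Phi(\CH_1)\otimes\Phi(\CH_2)\rightarrow\varinjlim_mR\mathrm{Hom}(a^*\CP_m,\CH_1\boxtimes\CH_2)\rightarrow\varinjlim_mR\mathrm{Hom}(a^*\CP_m,\psi_{(x)}(\CF_1\boxtimes\CF_2)).
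\]
The first map is an isomorphism by Lemma \ref{lem_coproduct}, and the second by Theorem \ref{thm_kunneth}.2.
\end{proof}

\section{Perversity}\label{sec_perv}

We end with the rigid analytic form of the relative perverse t-structure of \cite{HS23}, and its relation to nearby cycles. The ring $\Lambda$ is still a field. The construction follows Gabber's method of perversity functions (\cite{Gab04}) and does not use flattening.

\begin{theorem}\label{thm_perv}
Let $f:X\rightarrow S$ be any map of rigid analytic varieties. There is a t-structure on $\Dzc(X)$ in which $\CF$ lies in degrees $\leq0$ (resp.\ $\geq0$) if and only if $\CF|_{X_s}$ lies in ${}^p\!D^{\leq0}$ (resp.\ ${}^p\!D^{\geq0}$) for every classical point $s\in S$.
\end{theorem}

\begin{proof}
These conditions are local, so the truncations glue, and we may assume $X$ and $S$ are affinoid. By (Z2), we work on $\CX=\Spec\CO(X)$. The restrictions to classical fibres are jointly conservative. So it suffices to find a t-structure for which they are all t-exact.

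Let $z\in\CX$ have reduced closure $Z$. Put $d(z)=\dim Z$, let $\delta(z)$ be the generic rank of the differential of $Z^{an}\rightarrow S$, and put $\pi(z)=\delta(z)-d(z)$. The costalk of $\CF$ at $z$ is the generic stalk of its $!$-restriction to $Z$. Let ${}^\pi\!D^{\leq0}$ (resp.\ ${}^\pi\!D^{\geq0}$) consist of the complexes whose stalk (resp.\ costalk) at each $z$ lies in degrees $\leq\pi(z)$ (resp.\ $\geq\pi(z)$).\\

\noindent\underline{Step 1}: this is a t-structure. Let $\CF\in{}^\pi\!D^{\leq-1}$ and $\CG\in{}^\pi\!D^{\geq0}$. Choose a stratification by irreducible strata $k$ on which $k^*\CF$ and $k^!\CG$ are lisse. Looking at generic points, we get $\mathrm{Hom}(k^*\CF,k^!\CG)=0$. Hence $\mathrm{Hom}(\CF,\CG)=0$.

We construct the truncations of a complex $\CF$ by noetherian induction on its support. Choose a smooth irreducible open $V$ of the support, with generic point $z$, on which $\CF$ is lisse and $f$ has constant rank. A point $z'\in V$ of codimension $c$ satisfies $\delta(z)-c\leq\delta(z')\leq\delta(z)$. So $\pi(z)\leq\pi(z')\leq\pi(z)+c$. By purity, the ordinary truncation of $\CF|_V$ at $\pi(z)$ is a truncation for $\pi$. The gluing construction of \cite[1.4.10]{BBDG}, with the induction hypothesis on the complement of $V$, gives the truncation of $\CF$.\\

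\noindent\underline{Step 2}: an inequality. Let $t\in\CO(S)$, let $z\in V(t)$, and let $z'\notin V(t)$ be a generisation of $z$. We claim that $\delta(z')\geq\delta(z)+1$. Put $\delta=\delta(z)$, and choose $w_1,\dots,w_\delta\in\CO(S)$ with $\omega=dw_1\wedge\cdots\wedge dw_\delta$ generically non-zero on $Z$. Choose a resolution of the closure of $z'$ which contains a prime divisor $E$ mapping onto $Z$. By generic smoothness, $\omega|_E\neq0$. If $t$ vanishes to order $m\geq1$ along $E$, then $t^{-1}dt\wedge\omega$ has residue $m\,\omega|_E\neq0$. So $dt\wedge\omega\neq0$, which proves the claim.\\

\noindent\underline{Step 3}: restriction to fibres. Let $i:V(t)\hookrightarrow\CX$, with complement $j$. Clearly $i^*$ is right t-exact. Let $\CG\in{}^\pi\!D^{\geq0}$ and $z\in V(t)$. By Step 2, $j^*\CG$ lies in ${}^p\!D^{\geq\delta(z)+1}$ for the middle perversity, on some Zariski neighbourhood of $z$. As $j$ is affine, $j_!$ is t-exact for the middle perversity, by Artin vanishing and duality for excellent schemes (\cite[XV, XVII]{ILO14}). So the costalk of $j_!j^*\CG$ at $z$ lies in degrees $\geq\pi(z)+1$. The triangle $j_!j^*\CG\rightarrow\CG\rightarrow i_*i^*\CG\rightarrow$ shows that the costalk of $i^*\CG$ at $z$ lies in degrees $\geq\pi(z)$. Thus $i^*$ is t-exact.

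Apply this successively to generators of the maximal ideal of $s$. On the fibre we have $\delta=0$, so the t-structure there is the perverse one.
\end{proof}

The next statement concerns the heart of this t-structure. For schemes, see \cite{HS23} and \cite{Kou26}.

\begin{corollary}
Assume $\ell\neq p$. If $\CF$ is elementary over $S$ and relatively perverse, then every $\psi_t(\CF)$ is perverse.
\end{corollary}

\begin{proof}
Relative perversity is stable under base change. By Theorem \ref{thm_nearby}.2, we may assume $S=D$ and $\psi_t=\psi_f$. We may also assume $X$ is affinoid. A point $z$ of $\Spec\CO(X)$ has $\delta(z)=1$ unless it lies in a classical fibre. So the perverse cohomology sheaves of $\CF[1]$ in non-zero degrees are supported on finitely many fibres. After shrinking the disc, $\CF[1]$ is perverse away from $f^{-1}(0)$. We conclude by the t-exactness of $\psi_f[-1]$ (\cite[Theorem 5.1]{Zho25a}).
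\end{proof}

\end{document}
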